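# Two-dimensional Yang–Mills–Higgs theory as a functorial quantum field theory with defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two-dimensional Yang–Mills theory coupled to a self-interacting Higgs field on Riemannian surfaces of arbitrary genus, and prove that it satisfies Segal's axioms. The gauge group is any compact connected Lie group, the Higgs representation is arbitrary, and no coupling is assumed small. The theory is a Hermitian symmetric monoidal functor from Riemannian bordisms with Wilson lines to Hilbert spaces. It is the limit of a state sum with two explicit local counterterms. The state space of a circle is an explicit $L^2$-space, on which the Hamiltonian has discrete spectrum and a unique ground state. On a closed surface, the law of the gauge field is equivalent to the pure Yang–Mills measure.

**Contents**

1. Introduction and summary
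2. Higgs fields in a smooth background
3. Riemannian bordisms and state spaces
4. State-sum construction
5. Behaviour under subdivision
6. The continuum limit
7. The Hamiltonian

## 1 Introduction and summary

A two-dimensional quantum field theory in the sense of Segal [Se] assigns a Hilbert space to each closed 1-manifold and an operator to each Riemannian bordism, so that glueing becomes composition. Runkel and Szegedy [RS] developed the case in which the operators see only the area. Their main example is pure Yang–Mills theory with Wilson lines, built from the state sum of [Mi, Wi]. That state sum is exactly invariant under subdivision, but the theory has no propagating fields: a state is a function of one holonomy.

Here we carry out the construction with dynamical matter. Throughout, we fix

- a compact connected Lie group $G$ with an invariant inner product on its Lie algebra $\mathfrak g$;
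- an orthogonal representation $V$ of $G$, of dimension $N$;
- an invariant real polynomial $P$ on $V$, of degree $n\ge4$, whose top-degree part is positive away from $0$.

The Yang–Mills–Higgs action is
$$\int_\Sigma \tfrac12|F|^2+\tfrac12|D\phi|^2+P(\phi).$$
An example is $SU(2)\times U(1)$ with a doublet and a double-well potential.

The state space $\mathcal H_Y$ of a circle $Y$ consists of gauge-invariant $L^2$-functions of a holonomy and a Higgs field on $Y$ (Definition 3.1). For $V=0$ it is the space of class functions used in [RS].

To define amplitudes, we cut the surface into triangles of size $\varepsilon$ and give each its usual heat-kernel weight. We spread the holonomy of each triangle over its interior and integrate over the Higgs field in the resulting smooth connection. Besides Wick ordering, we insert a mass counterterm and a vacuum counterterm, both sums over triangles and given in (4.2). Our main result is the following (Theorem 6.2).

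**Theorem 1.1.** *As $\varepsilon\to0$, the state sums converge in Hilbert–Schmidt norm, to a limit which is independent of the approximation. The limits form a Hermitian symmetric monoidal functor*
$$\mathcal Z:\mathcal Bord_2^{\,\mathrm{Riem},G}\longrightarrow\mathcal Hilb,\qquad Y\longmapsto\mathcal H_Y,$$
*on the category of Riemannian bordisms with product collars and Wilson lines.*

In [RS] the operator of a cylinder must tend to the identity as the cylinder shrinks. This holds here too (Theorem 7.1).

**Theorem 1.2.** *One has $\mathcal Z(Y\times[0,t])=e^{-t\mathsf H_Y}$ for a self-adjoint operator $\mathsf H_Y$ on $\mathcal H_Y$, and these operators are of trace class. For a circle without marked points, the lowest eigenvalue of $\mathsf H_Y$ is simple.*

Both theorems rest on a result for closed surfaces (Theorem 6.1).

**Theorem 1.3.** *On every closed oriented Riemannian surface, the renormalised Higgs integral converges in $L^1$ of the Yang–Mills measure. The limit is almost everywhere positive.*

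The pure Yang–Mills measure on surfaces is due to Sengupta [Sen] and Lévy [Lé]. The abelian Higgs model in flat space was constructed in [BFS, Ki]; see also [CC, BCCKM]. The non-abelian measure on the flat torus was recently constructed by Bringmann, Cao, Hairer and Zhao [BCHZ], using stochastic quantisation. Segal's axioms were proved for $P(\phi)_2$ by Pickrell [Pi] and Lin [Lin], and for Liouville theory in [GKRV]. We do not know an earlier construction of the non-abelian Higgs model on general surfaces, or an earlier proof of Segal's axioms for it.

The proof replaces exact subdivision invariance by an approximate one. For every gauge field, the Higgs integral is bounded by the exponential of a power of $|\log\varepsilon|$. It therefore suffices to compare a mesh with one refinement, with an error $\varepsilon^c$, and powers of $|\log\varepsilon|$ may be lost freely. This is Nelson's strategy (see [Si]), and the use of the diamagnetic inequality for the bound goes back to [BFS].

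In one refinement step the connection changes by a rapidly oscillating field which is abelian to leading order. After a gauge transformation and an integration by parts, this field acts as a potential. Its local average is the change in the mass counterterm; for the abelian Laplacian such a counterterm appears in [MM]. Finally, the squared distance between two state sums of a bordism is a combination of three partition functions of its double. So convergence needs no estimates at the boundary.

**Remark 1.4.** Our approximations discretise only the gauge field. We do not identify our theory on the torus with the measure of [BCHZ], and we do not treat infinite volume.

Section 2 collects facts about a Higgs field in a smooth connection. Sections 3 and 4 define the bordism category and the state sum. Section 5 contains the main estimate, and Sections 6 and 7 deduce the theorems.

## 2 Higgs fields in a smooth background

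We need estimates whose dependence on the connection is explicit. Constants $C,c>0$ may change from line to line. They never depend on the connection, and they can be chosen uniformly when the metric varies in a compact family. Until Section 2.3 the surface $\Sigma$ is closed.

### 2.1 Heat kernels and determinants

Let $\Delta_0\ge0$ be the scalar Laplacian and $p_t$ its heat kernel. Let $A$ be a smooth connection on a principal $G$-bundle, and $E$ the associated bundle with fibre $V$. We write $D$ for the covariant derivative and $\Delta_A=D^*D$. The curvature $F$ is regarded as a section of the adjoint bundle.

Call $H=\Delta_A+M$ *admissible* if $M$ is a smooth symmetric endomorphism of $E$ with $M\ge1$. The Feynman–Kac formula gives the diamagnetic inequality [HSU]
$$|e^{-tH}(x,y)|\le e^{-t}p_t(x,y).\tag{2.1}$$
Hence the kernel of $H^{-s}$ is dominated by that of $(\Delta_0+1)^{-s}$ for $s>0$, and $\operatorname{tr}H^{-s}\le C_s$ for $s>1$. The kernel $K_0$ of $(\Delta_0+1)^{-1}$ has a logarithmic singularity.

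Put $\ell(r)=-\frac1{2\pi}(\log\frac r2+\gamma_E)$, with $\gamma_E$ Euler's constant. If nearby fibres are identified by parallel transport, the heat kernel expansion gives, as $y\to x$,
$$H^{-1}(x,y)=\ell(d(x,y))+\Gamma_H(x)+o(1),\qquad \Gamma_H(x)=\int_0^\infty\Big(e^{-tH}(x,x)-\frac{e^{-t}}{4\pi t}\Big)dt.\tag{2.2}$$
The first two heat coefficients do not involve $A$. So the zeta determinants of two admissible operators satisfy
$$\log\frac{\det H'}{\det H}=\int_0^\infty\Big(\operatorname{tr}e^{-tH}-\operatorname{tr}e^{-tH'}-\frac{e^{-t}}{4\pi}\int_\Sigma(\operatorname{tr}M'-\operatorname{tr}M)\Big)\frac{dt}t.\tag{2.3}$$
In particular $\det(\Delta_A+1)\ge\det(\Delta_0+1)^N$.

In the radial gauge on a small ball of radius $r$ one has $D=d+\alpha$, with
$$|\alpha|\le Cr\|F\|_\infty,\qquad|\nabla\alpha|\le C\big(\|F\|_\infty+r\|DF\|_\infty+r^2\|F\|_\infty^2\big).\tag{2.4}$$

**Lemma 2.1.** *Let $D=d+\alpha$ on a small ball $B(x,r)$, with $|\alpha|\le a$, $|\nabla\alpha|\le a'$ and $a\le a'$. A Brownian loop $\gamma$ at $x$ of duration $t\le1$ leaves the ball with probability at most $Ce^{-cr^2/t}$. On the event that it stays inside,*
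$$\Big\|\oint_\gamma\alpha\Big\|_{L^p}\le C_pa't,\qquad\Big\|\operatorname{hol}_\gamma-1+\oint_\gamma\alpha\Big\|_{L^p}\le C_p(a^2t+a'^2t^2).$$

*Proof.* Each half of the loop has density $p_{t/2}(\cdot,x)/p_t(x,x)\le C$ with respect to Brownian motion $X$. So we may work with $X$, stopped at its exit from the ball, for which the exit bound is standard.

The transport $h$ is orthogonal and solves the Itô equation
$$dh=-\alpha(dX)h+(\alpha\cdot\alpha-\operatorname{div}\alpha)h\,dt.$$
Burkholder's inequality bounds $h-1$ in $L^p$ by $C_p(a\sqrt t+a't)$. Inserting this in the equation gives the second estimate. For the first, subtract from $\alpha$ the differential of a function that is linear in normal coordinates, so that $|\alpha|\le Ca'd(x,\cdot)$. Then apply Burkholder's inequality again. ∎

**Corollary 2.2.** *If $b$ is large, $|F|,|M|\le b^2$ and $|DF|\le b^3$, then $|\Gamma_H|\le C\log b$.*

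*Proof.* For $t\le b^{-2}$, use (2.4) and Lemma 2.1 with $r=1/b$. They bound the integrand in (2.2) by $Ct^{-1}(b^2t+e^{-c/(b^2t)})$. For larger $t$ use (2.1). ∎

### 2.2 The interaction

Let $\mathbb P_H$ be the centred Gaussian measure with covariance $H^{-1}$. Let $Q(x,\cdot)$ be a polynomial on $E_x$ of degree at most $n$, with bounded coefficients. Write $\exp(\frac12\Gamma_H\cdot\partial^2)Q=\sum_j\langle Q_j(x),\phi^{\otimes j}\rangle$ with symmetric tensors $Q_j$, and set
$$I_Q(\phi)=\sum_j\int_\Sigma\langle Q_j,{:}\phi^{\otimes j}{:}\rangle,$$
where the Wick powers refer to $\mathbb P_H$. If two jointly Gaussian fields have cross-covariance $K$, two such expressions satisfy Wick's formula
$$\mathbb E[II']=\sum_jj!\iint\langle Q_j(x),K(x,y)^{\otimes j}Q_j'(y)\rangle.\tag{2.5}$$

By (2.2), $I_Q$ is Wick ordered with respect to the kernel $\ell$. Indeed, mollify $\phi$ on small balls and Wick order $Q$ with the mollified $\ell$. Dominated convergence in (2.5) shows that the result converges to $I_Q$ in $L^2$. Thus $I_Q$ is *local*: its part over an open set is a limit in probability of functions of the field on that set. These functions do not depend on $M$ or on the rest of the surface.

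A quadratic term can be moved between the interaction and the Gaussian measure. If $H$ and $H+M_1$ are admissible and $Q=\frac12\langle\phi,M_1\phi\rangle$, then
$$\det(H)^{-1/2}e^{-I_Q}\,\mathbb P_H=\det(H+M_1)^{-1/2}\,\mathbb P_{H+M_1}.\tag{2.6}$$
The two sides are proportional [GJ, Sec. 9.3]. Along $sM_1$, both total masses have logarithmic derivative $-\frac12\int\operatorname{tr}(M_1\Gamma_{H+sM_1})$, by the definition of $I_Q$ and by (2.3).

We will use hypercontractivity [Si] in the following form. A polynomial $O$ of degree at most $n$ in a Gaussian field satisfies $\mathbb P(|O|>s\|O\|_2)\le C\exp(-cs^{2/n})$.

**Lemma 2.3.** *Suppose that $Q$ has the same top-degree part as $P$, and that its coefficients and $\Gamma_H$ are bounded by $b\ge2$. Then $\mathbb Ee^{-I_Q}\ge\exp(-b^C)$ and $\mathbb Ee^{-2I_Q}\le\exp(b^C)$.*

*Proof.* The first bound is Jensen's inequality. For the second, define $I^{(i)}$ for $i\ge1$ by replacing the Wick powers of $\phi$ with those of $e^{-\tau H}\phi$, where $\tau=e^{-i}$. This field has variance at most $Ci$, so $I^{(i)}\ge-(b+i)^C$.

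All covariances involved are dominated by $K_0$, and $\|(1-e^{-\tau H})H^{-1}\|_{HS}\le\tau^{1/4}\|H^{-3/4}\|_{HS}$. So (2.5) gives $\|I_Q-I^{(i)}\|_2\le b^Ce^{-ci}$. Hence $I_Q<-(b+i)^C-b^C$ has probability at most $C\exp(-ce^{ci})$. Summing over $i$ proves the bound. ∎

**Lemma 2.4.** *Let $H=\Delta_A+M$ and $H'=\Delta_{A'}+M'$ be admissible on the same bundle, with $\pm(H'-H)\le\delta H$ and $\delta\le\frac12$. Suppose that $A'-A$, $M$, $M'$, $\Gamma_H$, $\Gamma_{H'}$ and the coefficients of $Q$ are bounded by $b\ge2$. Couple the fields by $\phi=H^{-1/2}\zeta$ and $\phi'=H'^{-1/2}\zeta$, with $\zeta$ a white noise. Then*
$$\|I_Q(\phi)-I_Q(\phi')\|_2\le b^C\delta^c.$$

*Proof.* Write $K,K'$ for the inverses and $B=A'-A$. Then $\|K-K'\|\le2\delta$ and
$$K-K'=K'(D'^*B+B^*D+M'-M)K.$$
The operators $K^{1/2}$ and $K'^{1/2}$ are bounded in the Schatten class $S_{9/4}$. By Hölder's inequality, $K-K'$ has $S_{3/4}$-quasinorm at most $Cb$. Interpolation bounds its trace norm by $Cb\delta^{1/4}$.

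The kernel of $K-K'$ is continuous, with diagonal $\Gamma_H-\Gamma_{H'}$. So the coefficients $Q_j$ for the two fields differ by at most $b^C\delta^{1/4}$ in $L^1$.

The Powers–Størmer inequality [PS] states that $\|K^{1/2}-K'^{1/2}\|_{HS}^2\le\|K-K'\|_1$. Hence the kernels of $K$, $K'$ and $K^{1/2}K'^{1/2}$ differ by at most $Cb\delta^{1/8}$ in $L^2$. All three are dominated by $K_0$. Now apply (2.5) and the Cauchy–Schwarz inequality. ∎

**Corollary 2.5.** *Assume the hypotheses of both lemmas, with $b\le|\log\varepsilon|^C$ and $\delta\le\varepsilon^c$. For some $c'>0$ and all small $\varepsilon$,*
$$\mathbb E\big|e^{-I_Q(\phi)}-e^{-I_Q(\phi')}\big|\le\varepsilon^{c'}\,\mathbb Ee^{-I_Q(\phi)}.$$
*Moreover, let $O$ be a polynomial in $\zeta$ of degree at most $n$, with $\|O\|_2\le\varepsilon^c$. Then $|O|>\varepsilon^{c/2}$ has probability at most $\varepsilon$ for the measure $e^{-I_Q}\mathbb P/\mathbb Ee^{-I_Q}$.*

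*Proof.* The Gaussian probability of the last event is at most $\exp(-\varepsilon^{-c''})$. By Lemma 2.3 and the Cauchy–Schwarz inequality, this outweighs both exponential weights and their normalisations. For the first claim, apply this to $O=I_Q(\phi)-I_Q(\phi')$. ∎

### 2.3 Amplitudes and glueing

This subsection adapts [Pi, Lin, GKRV] to bundles. Let $\Sigma$ have a boundary with a product collar, and let $A$ be flat near it.

For a closed 1-manifold $Y$ with a connection, put $\Omega=(1+D_Y^*D_Y)^{1/2}$. Let $\mu_Y$ be the centred Gaussian measure with covariance $(2\Omega)^{-1}$.

Let $H_\Sigma$ be $\Delta_A+1$ with Dirichlet conditions, $\mathcal P$ its Poisson operator, and $\mathcal N$ its Dirichlet-to-Neumann operator. On the collar $\Delta_A+1=-\partial_t^2+\Omega^2$, so $\mathcal N-\Omega$ is smoothing. Define
$$\psi_\Sigma(\varphi)=\det(H_\Sigma)^{-1/2}\det(\Omega)^{-1/4}\,e^{-\frac12\langle\varphi,(\mathcal N-\Omega)\varphi\rangle}\;\mathbb E_{H_\Sigma}\,e^{-I_Q(\phi+\mathcal P\varphi)}.\tag{2.7}$$
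If $\varphi$ has law $\mu_{\partial\Sigma}$, the law of $\phi+\mathcal P\varphi$ is equivalent to that of the free field on the double, restricted to $\Sigma$. So (2.7) is defined almost everywhere, by locality. For closed $\Sigma$ the boundary terms are absent.

**Proposition 2.6.** *Let $\Sigma=\Sigma_1\cup_Y\Sigma_2$, with product collars and with $A$ flat near all boundaries. For almost all data $\varphi=(\varphi_1,\varphi_2)$ on $\partial\Sigma$,*
$$\psi_\Sigma(\varphi)=\int\psi_{\Sigma_1}(\varphi_1,\chi)\,\psi_{\Sigma_2}(\varphi_2,\chi)\,\mu_Y(d\chi).$$

*Proof.* Let $\mathcal R$ be the sum of the $Y$-blocks of $\mathcal N_1$ and $\mathcal N_2$. Let $\chi_0=(\mathcal P\varphi)|_Y$, which is smooth. Since $\mathcal P$ minimises energy, for smooth data
$$\sum_i\langle(\varphi_i,\chi),\mathcal N_i(\varphi_i,\chi)\rangle=\langle\varphi,\mathcal N\varphi\rangle+\langle\chi-\chi_0,\mathcal R(\chi-\chi_0)\rangle.$$
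After the terms with $\Omega$ are subtracted, this identity extends to distributions.

Multiply $\mu_Y$ by the two quadratic exponentials from (2.7). By the identity, the result is the quadratic exponential for $\Sigma$, times $\det_{\rm Fr}((2\Omega)^{-1}\mathcal R)^{-1/2}$, times the Gaussian law with mean $\chi_0$ and covariance $\mathcal R^{-1}$.

By the Markov property, this is the law of $(\phi+\mathcal P\varphi)|_Y$. Given $\chi$, the fields on the two sides are independent and have the laws used in $\psi_{\Sigma_1}$ and $\psi_{\Sigma_2}$. The interaction splits by locality.

The remaining factors agree by the Burghelea–Friedlander–Kappeler formula [BFK, Lee],
$$\det H_\Sigma=\det H_{\Sigma_1}\det H_{\Sigma_2}\det(\Omega)\det\nolimits_{\rm Fr}((2\Omega)^{-1}\mathcal R).$$
The local constant in that formula is $1$ for a one-dimensional cut with a product collar. ∎

## 3 Riemannian bordisms and state spaces

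We now describe the source category and the value of the functor on objects.

An object of $\mathcal Bord_2^{\,\mathrm{Riem},G}$ is a closed oriented Riemannian 1-manifold $Y$ with finitely many marked points. Each point carries a sign and a finite-dimensional unitary representation of $G$. Let $R_Y$ be the tensor product of these representations, dualised at the negative points.

A morphism is an isometry class of compact oriented Riemannian bordisms with finitely many *Wilson lines*. These are oriented piecewise geodesic curves labelled by representations. They are closed or end at matching marked points, and they may cross. Near the boundary, the metric and the lines have product form.

As in [RS], we obtain identities by allowing components which are cylinders of length zero. Reversing the orientations of a bordism and its lines defines $\Sigma^\dagger$. A functor is *Hermitian* if it sends $\Sigma^\dagger$ to the adjoint operator.

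Choose finitely many vertices on $Y$, including the marked points and at least one on each component. A family $u$ of elements of $G$, one per edge, defines a flat bundle on $Y$ which is trivialised at the vertices. Let $\mu_u$ be its Gaussian measure from Section 2.3. Set $\nu_Y=du\,\mu_u(d\varphi)$, where $du$ is normalised Haar measure.

**Definition 3.1.** The *state space* $\mathcal H_Y$ consists of the functions in $L^2(\nu_Y;R_Y)$ which are equivariant under gauge transformations at the vertices.

By invariance of Haar measure, adding a vertex gives a canonically isomorphic space. Isometries act unitarily, and $\mathcal H_{Y\sqcup Y'}=\mathcal H_Y\otimes\mathcal H_{Y'}$.

## 4 State-sum construction

In this section we define the approximate amplitudes. They satisfy the glueing law exactly.

### 4.1 Meshes and lattice gauge fields

An *$(\varepsilon,\theta)$-mesh* $T$ is a decomposition of $\Sigma$ into geodesic triangles $f$, with disjoint interiors and diameter at most $\varepsilon/\theta$. Each $f$ carries a smooth function $\omega_f\ge0$ such that
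$$\int\omega_f=1,\qquad\omega_f\le\theta^{-1}\varepsilon^{-2},\qquad|d\omega_f|\le\theta^{-1}\varepsilon^{-3}.$$
The support of $\omega_f$ must lie in $f$, at distance at least $\theta\varepsilon$ from $\partial f$.

Triangles need not meet edge to edge, so any two meshes can be glued along a boundary. We say that $T'$ *refines* $T$ if each of its triangles lies in one of $T$; the functions $\omega$ need not be related.

For some $\theta$, edge-to-edge meshes exist for all small $\varepsilon$. One subdivides a fixed smooth triangulation regularly and replaces the edges by geodesics. From now on constants may depend on $\theta$, and $\varepsilon$ is small.

**Lemma 4.1.** *Let $T_1,T_2$ be $(\varepsilon,\theta)$-meshes on a closed surface. There are $(\varepsilon,\theta')$-meshes $T_0,S_1,S_2$, with $\theta'$ independent of $\varepsilon,T_1,T_2$, such that $S_i$ refines $T_0$ and $T_i$.*

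*Proof.* Start with an edge-to-edge mesh $T_0$. Move its vertices one at a time, within balls of radius $c_0\varepsilon$. Place each vertex at distance at least $c\varepsilon$ from the edges of $T_1$ and $T_2$. Require also that the geodesics to the neighbours already placed stay at distance at least $c^2\varepsilon$ from the vertices of $T_1$ and $T_2$. These conditions exclude an area $O(c\varepsilon^2)$, so they can be met for small $c$.

A non-empty intersection of a triangle of $T_0$ with one of $T_i$ is now a convex polygon with at most six sides. Its side lengths are comparable to $\varepsilon$, and its angles are bounded away from $0$ and $\pi$. Cut these polygons along diagonals to obtain $S_i$. ∎

Let $(t_a)$ be an orthonormal basis of $\mathfrak g$, and let $q_t$ be the heat kernel of $\frac12\sum t_a^2$ on $G$. Put $\mathsf C=-\sum t_a^2\in\operatorname{End}V$. For a piecewise geodesic graph whose faces are discs, the Yang–Mills measure on edge variables is
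$$\mathrm{YM}(dU)=\prod_fq_{|f|}(U_{\partial f})\,dU,$$
where $|f|$ is the area. It is consistent under subdivision [Wi, Lé]. On a closed surface it therefore defines one finite measure, also written $\mathrm{YM}$, on the holonomies of all piecewise geodesic paths.

Almost every $g\in G$ has a unique shortest logarithm $X$. If $g$ has density $q_t$ with $t\le1$, then $X$ is symmetric. Standard heat kernel estimates give
$$\mathbb P(|X|>s)\le Ce^{-cs^2/t},\qquad\mathbb E\,X^*X=t\,\mathsf C+O(t^{3/2})\quad\text{in }\operatorname{End}V.\tag{4.1}$$

**Lemma 4.2.** *Let $\Sigma$ be closed and connected. Let $O$ be a set of faces, connected through edges, with total area at least $a$. Fix a rooted tree in the graph which uses no edge shared by two faces of $O$. For faces $f\notin O$ reached by the tree, let $g_f$ be the holonomy around $f$, transported to the root. Then the joint distribution of the $g_f$ under $\mathrm{YM}$ is at most $C_a\prod q_{|f|}(g_f)\,dg_f$.*

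*Proof.* Integrating out edges merges $O$ into one face, whose weight is at most $C_a$. Extend the tree to a spanning tree and gauge its variables to $1$. Choose a dual spanning tree which avoids it, rooted at the merged face.

Every other face contains exactly once the edge leading to its parent. Starting at the leaves, we can therefore replace these edge variables by the face holonomies, preserving Haar measure. ∎

### 4.2 Connections from lattice gauge fields

A lattice gauge field $U$ defines a flat bundle near the edges of $T$. For each triangle choose a vertex $x_f$, and let the *flux* $X_f$ be minus the shortest logarithm of $U_{\partial f}$ at $x_f$. Extend the bundle over $f$ using the connection
$$d+X_fa_f,\qquad da_f=\omega_f\,\mathrm{vol}.$$
The result is a smooth connection $A_T(U)$, whose curvature on $f$ is $X_f\omega_f$. Up to isomorphism it does not depend on $a_f$, on $x_f$ or on the orientation. The construction commutes with gauge transformations.

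**Lemma 4.3.** *Let $T'$ refine $T$, both being $(\varepsilon,\theta)$-meshes. For $\sigma\in T'$ let $f(\sigma)\in T$ be the triangle containing it. There are real 1-forms $b_\sigma$, independent of $U$ and supported inside $f(\sigma)$, with*
$$db_\sigma=(\omega_\sigma-\omega_{f(\sigma)})\,\mathrm{vol},\qquad|b_\sigma|\le C\varepsilon^{-1},\qquad|\nabla b_\sigma|\le C\varepsilon^{-2},$$
*and with the following property. If all $|X_\sigma|\le\delta$ and $\delta$ is small, the identification of the two bundles near the edges of $T$ extends to $\Sigma$. In the radial gauge of $A_T$ on each $f$ it satisfies*
$$X_f=\sum_{\sigma\subset f}X_\sigma+O(\delta^2),\qquad A_{T'}-A_T=\sum_{\sigma\subset f}X_\sigma b_\sigma+O(\delta^2/\varepsilon).$$

*Proof.* Rescale so that $\varepsilon=1$. Put both connections in radial gauge from $x_f$, and take radial primitives $a_f,a_\sigma$. Parallel transport along paths of bounded length is $1+O(\delta)$. So the connection forms are $X_fa_f$ and $\sum X_\sigma a_\sigma+O(\delta^2)$. Comparing holonomies around $\partial f$ gives the first formula.

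On a collar of $\partial f$ of fixed width, both connections are flat and $a_\sigma-a_f=dh_\sigma$, with $h_\sigma(x_f)=0$. The identification there is a gauge transformation $g$. Its differential equation gives $\log g=-\sum X_\sigma h_\sigma+O(\delta^2)$ in $C^1$. Extend it as $\exp(\chi\log g)$, where the cutoff $\chi$ equals $1$ near $\partial f$. Then take $b_\sigma=a_\sigma-a_f-d(\chi h_\sigma)$. ∎

### 4.3 The state sum

For a function $k$ of the distance, write $\langle k\rangle_f=\iint\omega_f(x)\omega_f(y)\,k(d(x,y))$. Put $\kappa_f=\langle\ell\rangle_f$. The counterterms are
$$\kappa_T=\sum_f|f|\,\kappa_f\,\omega_f,\qquad v_T=\frac{\operatorname{tr}\mathsf C}2\sum_f|f|\Big\langle\frac{\ell^2}2-\frac\ell{2\pi}\Big\rangle_f.\tag{4.2}$$
Let $\psi_T^U$ be the amplitude (2.7) for the connection $A_T(U)$ and the polynomial
$$Q=P(\phi)-\tfrac12|\phi|^2-\tfrac12\kappa_T\langle\phi,\mathsf C\phi\rangle.$$
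The middle term removes the auxiliary mass in (2.7).

Let $\mathcal W(U)$ be the tensor product of the holonomies of the Wilson lines in their representations, with traces for closed lines. Take any graph containing the edges of $T$ and the Wilson lines.

**Definition 4.4.** The *state sum* is
$$\mathcal Z_T(\Sigma)(u,\varphi)=e^{v_T}\int\mathcal W(U)\,\psi_T^U(\varphi)\prod_{\text{faces }f}q_{|f|}(U_{\partial f})\,dU_{\rm int}.$$
The integral is over the interior edge variables, and $u$ denotes those on the boundary.

This is an equivariant kernel, independent of the auxiliary graph. For closed $\Sigma$ we write $z_T(U)=e^{v_T}\psi_T^U$, so that $\mathcal Z_T(\Sigma)=\int\mathcal Wz_T\,d\mathrm{YM}$.

**Proposition 4.5.**

1. *For closed $\Sigma$ there is $n_0\ge1$ such that $0<z_T\le\exp(|\log\varepsilon|^{n_0})$ almost everywhere.*
2. *The state sums are Hilbert–Schmidt operators, compatible with adjoints and disjoint unions, and*
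$$\mathcal Z_{T_2\cup T_1}(\Sigma_2\circ\Sigma_1)=\mathcal Z_{T_2}(\Sigma_2)\,\mathcal Z_{T_1}(\Sigma_1).$$

*Proof. Part 1:* The fluxes are bounded, so Corollary 2.2 gives $|\Gamma|\le C|\log\varepsilon|$. Also $|\kappa_T|\le C|\log\varepsilon|$ and $|v_T|\le C|\log\varepsilon|^2$. Apply Lemma 2.3 and the lower bound on the determinant.

*Part 2:* The counterterms and the face weights factorise over the two pieces. Without Wilson lines, the glueing formula thus follows from Proposition 2.6 and Tonelli's theorem. Applied to the double, it shows by Part 1 that the kernel is square integrable. Since $\mathcal W$ is bounded, Fubini's theorem gives the general case. The other claims follow from the definition. ∎

## 5 Behaviour under subdivision

In this section $\Sigma$ is closed and connected, and $T'$ refines $T$, both being $(\varepsilon,\theta)$-meshes. We prove the following substitute for subdivision invariance.

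**Proposition 5.1.** *One has $|z_{T'}/z_T-1|\le\varepsilon^c$ outside an event of $\mathrm{YM}$-measure at most $\exp(-|\log\varepsilon|^{n_0+1})$.*

Put
$$\Lambda=\varepsilon^{-1/100},\qquad k=|\log\varepsilon|^{n_0+2}.$$
We will discard at most $\varepsilon^{-C}$ events, each of measure at most $Ce^{-ck}$. Their union is the *bad event*, and all estimates below hold off it. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le|\log\varepsilon|^Cb$. The two connections are denoted $A$ and $A'$.

### 5.1 Estimates for the fluxes

By Lemma 4.2 and (4.1), we may assume that all fluxes are at most $k\varepsilon$. Both connections then have $F\prec\varepsilon^{-1}$ and $DF\prec\varepsilon^{-2}$. Identifying the bundles by Lemma 4.3, we have $A'-A\prec1$.

The next lemma uses a gauge built scale by scale, as in [Ch].

**Lemma 5.2.** *There is a Euclidean bundle $E^\perp$ of bounded rank, with a metric connection $D^\perp$, and a trivialisation of $E\oplus E^\perp$ in which $D\oplus D^\perp=d+a$ with $a\prec1$.*

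*Proof.* Choose meshes at the scales $2^j\varepsilon\le k^{-2}$, starting with $T$. Join consecutive ones by Lemma 4.1. We may assume that all fluxes at scale $2^j\varepsilon$ are at most $k2^j\varepsilon$. By Lemma 4.3, each of the $O(|\log\varepsilon|)$ steps changes the connection by $O(k)$. So $A-A_*\prec1$ for a connection $A_*$ whose curvature is $O(k^3)$.

Cover $\Sigma$ by finitely many fixed balls, with radial gauges $g_i$ for $A_*$ and cutoffs satisfying $\sum\chi_i^2=1$. Then $\iota\phi=(\chi_ig_i\phi)_i$ is an isometric embedding into a trivial bundle, and $d\circ\iota-\iota\circ D\prec1$. Let $E^\perp$ be the orthogonal complement of its image, and let $D^\perp$ be the projection of $d$. ∎

Next let $\mathcal B$ be a ball of radius at most $\varepsilon\Lambda^5$ about a vertex $o$ of $T$. In the radial gauge for $A$, both connection forms are $O_\prec(\Lambda^5)$ near $\mathcal B$.

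Choose a spanning tree in the graph of the triangles $\sigma\in T'$ which meet $\mathcal B$. Let $\xi_\sigma\in\mathfrak g$ be the flux $X_\sigma$, transported to $o$ along this tree. Paths in the tree have length $O(\varepsilon\Lambda^{10})$. So the transport of $X_\sigma$ by $A$ or $A'$, along any path of such length near $\mathcal B$, is in this gauge
$$\xi_\sigma+O_\prec(\varepsilon^2\Lambda^{15}).\tag{5.1}$$

**Lemma 5.3.** *Given deterministic real coefficients, the following hold outside an event of measure $Ce^{-ck}$:*
$$\sum c_\sigma\xi_\sigma\prec\varepsilon\Big(\sum c_\sigma^2\Big)^{1/2},\qquad\sum c_{\sigma\sigma'}\xi_\sigma^*\xi_{\sigma'}-\sum|\sigma|\,c_{\sigma\sigma}\,\mathsf C\prec\varepsilon^2\Big(\sum c_{\sigma\sigma'}^2\Big)^{1/2}.$$

*Proof.* By Lemma 4.2 we may treat the $\xi_\sigma$ as independent and symmetric. Truncate them at $k\varepsilon$. Hoeffding's inequality controls the linear sum and the diagonal terms. The error in the mean coming from (4.1) is $O(\varepsilon^3\sum|c_{\sigma\sigma}|)$, which is smaller than the stated bound.

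Condition on the $\xi_\sigma$ up to sign. The off-diagonal sum is then a quadratic polynomial in independent random signs, and Bonami's inequality [OD, Ch. 9] gives the required tail bound. ∎

### 5.2 Comparison of the Laplacians

Choose a constant $m\prec1$ so large that
$$H=\Delta_A+m-\kappa_T\mathsf C,\qquad H'=\Delta_{A'}+m-\kappa_{T'}\mathsf C$$
are admissible. By (2.6), with $Q=P-\frac m2|\phi|^2$,
$$z_T=e^{v_T}\det(H)^{-1/2}\,\mathbb E_He^{-I_Q},\qquad z_{T'}=e^{v_{T'}}\det(H')^{-1/2}\,\mathbb E_{H'}e^{-I_Q}.\tag{5.2}$$

**Proposition 5.4.** *After a gauge transformation $e^\lambda$ of $A'$, with $\lambda\prec\varepsilon$ and $D\lambda\prec1$, one has*
$$\langle\phi,(H'-H)\phi\rangle=4\int\langle D_1\phi,\beta D_2\phi\rangle+2\int\langle D\phi,B_1\phi\rangle+r(\phi).\tag{5.3}$$
*Here $D_1,D_2$ refer to an oriented orthonormal frame. The section $\beta$ and the 1-form $B_1$ take antisymmetric values, and*
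$$\beta\prec\varepsilon,\qquad B_1\prec\Lambda^{-1},\qquad r(\phi)\prec\Lambda^{-1}\|\phi\|^2+\varepsilon\Lambda^2\|\phi\|\,\|D\phi\|.$$
*In particular $\pm(H'-H)\le\delta H$ with $\delta\prec\Lambda^{-1}$.*

*Proof. Step 1: Hodge decomposition.* Take an isothermal coordinate $z$ at $x_\sigma$, in which the metric is $(1+O(|z|))|dz|^2$. In the $z$-plane write
$$b_\sigma=*d\beta^0_\sigma+d\lambda^0_\sigma.$$
Both functions are convolutions of $b_\sigma$ with first derivatives of $\ell$. In particular, $-\beta_\sigma^0$ is the $\ell$-potential of $(\omega_\sigma-\omega_{f(\sigma)})\,\mathrm{vol}$. The functions are bounded by $C\varepsilon/(\varepsilon+|z|)$, and their gradients by $C\varepsilon/(\varepsilon+|z|)^2$.

Cut them off smoothly at distance $\rho=\varepsilon\Lambda$, obtaining $\beta_\sigma$ and $\lambda_\sigma$. Then
$$b_\sigma=*d\beta_\sigma+d\lambda_\sigma+\eta_\sigma,\qquad|\eta_\sigma|\le C\varepsilon\rho^{-2},$$
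with all terms supported in $B(x_\sigma,\rho)$. Extend $X_\sigma$ to this ball by radial transport for $A$. Then $DX_\sigma\prec\rho$ by (2.4).

Set $\beta=\sum X_\sigma\beta_\sigma$ and $\lambda=\sum X_\sigma\lambda_\sigma$. At every point,
$$\sum(\beta_\sigma^2+\lambda_\sigma^2)\prec1,\qquad\sum|\eta_\sigma|^2\le C\varepsilon^{-2}\Lambda^{-2},\qquad\sum(|d\beta_\sigma|+|d\lambda_\sigma|)\prec\varepsilon^{-1}.$$
Apply (5.1) and Lemma 5.3 on a net of spacing $\varepsilon^3$, and use the gradient bounds between its points. This gives, everywhere,
$$\beta,\lambda\prec\varepsilon,\qquad\sum X_\sigma\eta_\sigma\prec\Lambda^{-1},\qquad D\beta,D\lambda\prec1.$$
The terms containing $DX_\sigma$ contribute only $O_\prec(\varepsilon\Lambda^3)$.

Replace $D'$ by $e^\lambda D'e^{-\lambda}=D'-D\lambda+O_\prec(\varepsilon)$. By Lemma 4.3,
$$B:=A'-A=*D\beta+B_1,\qquad B_1\prec\Lambda^{-1}.$$

*Step 2: Integration by parts.* Stokes' theorem for the 1-form $\langle D\phi,\beta\phi\rangle$ gives
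$$\int\langle D\phi,(*D\beta)\phi\rangle=2\int\langle D_1\phi,\beta D_2\phi\rangle-\int\langle F\phi,\beta\phi\rangle.$$
Expanding $\|(D+B)\phi\|^2$, we obtain (5.3) with $r(\phi)=\int\langle\phi,W\phi\rangle$, where
$$W=B^*B-F^*\beta-\beta^*F-(\kappa_{T'}-\kappa_T)\mathsf C\prec1.$$

*Step 3: Averaging.* By Step 1 and Lemma 4.3,
$$W=\sum_{\sigma,\sigma'}w_{\sigma\sigma'}X_\sigma^*X_{\sigma'}-(\kappa_{T'}-\kappa_T)\mathsf C+O_\prec(\Lambda^{-1}),$$
$$w_{\sigma\sigma'}=\langle d\beta_\sigma,d\beta_{\sigma'}\rangle-\omega_{f(\sigma)}\beta_{\sigma'}-\beta_\sigma\,\omega_{f(\sigma')}.$$
We have $\int|w_{\sigma\sigma'}|\le C$, and $w_{\sigma\sigma'}=0$ unless the two triangles are within distance $2\rho$.

Let $(\cdot,\cdot)_\ell$ be the bilinear form with kernel $\ell$, and abbreviate $\omega=\omega_{f(\sigma)}$. Up to an error $O_\prec(\Lambda^{-2})$ from the cutoff and the coordinate,
$$\int w_{\sigma\sigma}=(\omega_\sigma-\omega,\omega_\sigma-\omega)_\ell+2(\omega,\omega_\sigma-\omega)_\ell=\kappa_\sigma-\kappa_{f(\sigma)}.\tag{5.4}$$

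Divide $\Sigma$ into the triangles $\square$ of a mesh at scale $\varepsilon\Lambda^2$. On each, use the gauge of (5.1) and apply Lemma 5.3 to $c_{\sigma\sigma'}=\int_\square w_{\sigma\sigma'}$. There are $O(\Lambda^6)$ non-zero coefficients, so the fluctuation is $O_\prec(\varepsilon^2\Lambda^3)=O_\prec(|\square|/\Lambda)$.

By (5.4), the mean equals $\mathsf C\int_\square(\kappa_{T'}-\kappa_T)$ up to an error of the same order. That error comes from a layer of width $\rho$ along $\partial\square$. So the average of $W$ over $\square$ is $O_\prec(\Lambda^{-1})$.

Comparing $\phi$ with its average by the Poincaré inequality, we get
$$\int_\square\langle\phi,W\phi\rangle\prec\Lambda^{-1}\|\phi\|_\square^2+\varepsilon\Lambda^2\|\phi\|_\square\|d\phi\|_\square.$$
Finally use $d=D+O_\prec(\Lambda^5)$ and sum over $\square$. ∎

### 5.3 Comparison of the determinants

We split the integral (2.3) at $\tau=\varepsilon^2\Lambda^6$.

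**Lemma 5.5.** *For $t\ge\tau$ one has $\operatorname{tr}e^{-tH'}-\operatorname{tr}e^{-tH}\prec\Lambda^{-1}e^{-t/2}$.*

*Proof.* Add $(D^\perp)^*D^\perp+1$ to both operators as a direct summand, and work in the trivialisation of Lemma 5.2. Let $H_s=(1-s)H+sH'$ and $L=\Delta_0+1$. Then $H_s\ge1$, and
$$H_s-L=d^*a_s+a_s^*d+M_s,\qquad a_s,M_s\prec1.$$
So $H_s$ and $L$ are comparable as forms, up to powers of $|\log\varepsilon|$.

Put $S_t=e^{-tH_s}$ and $S^0_t=e^{-tL}$. We must bound $\partial_s\operatorname{tr}S_t=-t\operatorname{tr}((H'-H)S_t)$. For $t\ge1$, the last statement of Proposition 5.4 suffices. Let $t\le1$.

On the contour $z\in-t^{-1}+e^{\pm i\pi/4}\mathbb R_+$, the resolvent identity gives
$$\big\|H_s^{j/2}\big((H_s-z)^{-1}-(L-z)^{-1}\big)\big\|\prec|z|^{(j-3)/2},\qquad j=0,1.$$
Integrating against $e^{-tz}$, we find $\|S_t-S_t^0\|\prec t^{1/2}$ and $\|d(S_t-S_t^0)\|\prec1$.

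Both semigroups satisfy $\|S_t\|_1\prec t^{-1}$ and $\|dS_t\|\prec t^{-1/2}$. Write $S_t$ as $S_{t/2}^2$ or as $S_{t/3}^3$, and change one factor at a time. This gives the trace-norm bounds
$$\|S_t-S_t^0\|_1\prec t^{-1/2},\qquad\|(S_t-S^0_t)d^*\|_1\prec t^{-1},\qquad\|d(S_t-S_t^0)d^*\|_1\prec t^{-3/2}.\tag{5.5}$$

In the first two terms of (5.3) we may replace $D$ by $d$, absorbing the error in $r$. Summing over eigenfunctions of $H_s$, the term $r$ contributes $O_\prec(\Lambda^{-1}+\varepsilon\Lambda^2t^{-1/2})$.

The first two terms have trace zero against $S_t^0$. Indeed, $S^0_t$ is scalar in the fibre, while $\beta$ and $B_1$ are traceless. By (5.5) they contribute $O_\prec(\varepsilon t^{-1/2}+\Lambda^{-1})$. For $t\ge\tau$, all these bounds are $O_\prec(\Lambda^{-1})$. ∎

The next lemma concerns a single mesh, so it applies to both $T$ and $T'$.

**Lemma 5.6.** *Put $\ell_\tau=\frac1{4\pi}(\log\tau+\gamma_E-2)$. There is a universal constant $c_0$ such that*
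$$\int_0^\tau\big(N\operatorname{tr}e^{-t\Delta_0}-\operatorname{tr}e^{-t\Delta_A}\big)\frac{dt}t=\operatorname{tr}\mathsf C\sum_f|f|\big\langle\tfrac12(\ell+\ell_\tau)^2+c_0\big\rangle_f+O_\prec(\Lambda^{-1}).$$
*Moreover, $e^{-t\Delta_A}(x,x)-\frac1{4\pi t}\prec\varepsilon^{-1}\Lambda^4$ for $t\le\tau$.*

*Proof. Step 1: Linearisation.* Let $\mathbb P_{x,t}$ be the law of the Brownian loop, and put
$$\mathbb M=\int_0^\tau\frac{dt}t\int_\Sigma dx\;p_t(x,x)\,\mathbb P_{x,t}.$$
The left side of the formula is $\frac12\int|\operatorname{hol}_\gamma-1|_{HS}^2\,d\mathbb M$. Restrict $\mathbb M$ to loops of diameter at most $r=\sqrt\tau\,|\log\varepsilon|$. The discarded mass is smaller than every power of $\varepsilon$.

Sort the base points into the triangles $\square$ of a mesh at scale $\varepsilon\Lambda^4$. Near each $\square$ use the gauge of (5.1), taking $T'=T$. By (2.4), the connection form is $O_\prec(\Lambda^4)$ and its gradient is $O_\prec(\varepsilon^{-1}\Lambda^4)$.

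By (5.1), the curvature differs from $\sum\xi_f\omega_f$ by a term of size $O_\prec(\Lambda^{15})$, with gradient $O_\prec(\varepsilon^{-1}\Lambda^{15})$. Taking radial primitives, the connection form differs from $\sum\xi_fa_f$ by $O_\prec(\Lambda^{19})$ in $C^1$. With $n_f=\oint_\gamma a_f$, Lemma 2.1 gives
$$\|\operatorname{hol}_\gamma-1\|_2\prec t\varepsilon^{-1}\Lambda^4,\qquad\Big\|\operatorname{hol}_\gamma-1+\sum\xi_fn_f\Big\|_2\prec t\Lambda^{19}.$$
The first bound proves the last claim of the lemma. Together, the two bounds let us replace $|\operatorname{hol}_\gamma-1|_{HS}^2$ by $|\sum\xi_fn_f|_{HS}^2$, with total error $O_\prec(\varepsilon\Lambda^{29})$.

*Step 2: Averaging.* The number $n_f$ does not depend on the primitive, and it vanishes unless $\gamma$ lies within $2r$ of $f$. Let $c_f=\frac12\int n_f^2\,d\mathbb M$. Step 3 shows that $c_f\prec1$.

Apply Lemma 5.3 to $c_{ff'}=\frac12\int_{\gamma(0)\in\square}n_fn_{f'}\,d\mathbb M$. These coefficients are $O_\prec(1)$, and $O_\prec(\Lambda^{14})$ of them are non-zero. So the fluctuation is $O_\prec(\varepsilon^2\Lambda^7)=O_\prec(|\square|/\Lambda)$. Summing over $\square$ gives $\operatorname{tr}\mathsf C\sum|f|c_f+O_\prec(\Lambda^{-1})$.

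*Step 3: Computation of $c_f$.* The Brownian loop measure on unrooted, unparametrised loops in an open set depends only on the conformal structure of that set [LW, APPS]. Passing to an isothermal coordinate at $f$ changes durations by a factor $1+O(r)$.

Since $n_f^2\ge0$, it follows that $c_f$ lies between the corresponding planar quantities for the cutoffs $\tau(1\pm Cr)$. Here we have dropped the restriction on the diameter. By the Cauchy–Schwarz inequality and the Gaussian tail of the diameter, this costs less than any power of $\varepsilon$.

In the plane choose $a_f$ divergence-free, so that $|\hat a_f(p)|=|\hat\omega_f(p)|/|p|$. The components $X^\parallel$ and $X^\perp$ of the loop along and across $p$ are independent Brownian bridges. Hence
$$\mathbb E\Big|\oint e^{i|p|X^\parallel}dX^\perp\Big|^2=2t\Big(1-\int_0^1e^{-t|p|^2\vartheta(1-\vartheta)}d\vartheta\Big).$$
Plancherel's theorem now gives the planar value
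$$\frac1{4\pi}\int_0^\tau\frac{dt}t\int_0^1d\vartheta\int_0^{t\vartheta(1-\vartheta)}\langle\omega_f,e^{-s\Delta_0}\omega_f\rangle\,ds.$$
This is a quadratic form in $\omega_f$. Its kernel at distance $\varrho$ is
$$\frac1{16\pi^2}\int_0^1J\Big(\frac{\varrho^2}{4\tau\vartheta(1-\vartheta)}\Big)d\vartheta,$$
where
$$J(y)=\frac12\int_y^\infty\log^2(s/y)\,e^{-s}ds=\frac12(\log y+\gamma_E)^2+\frac{\pi^2}{12}+O(\sqrt y).$$
Since $\int_0^1\log(\vartheta(1-\vartheta))\,d\vartheta=-2$, the kernel equals $\frac12(\ell(\varrho)+\ell_\tau)^2+c_0+O(\varrho/\sqrt\tau)$. On $f\times f$ the error is $O(\Lambda^{-3})$. ∎

*Proof of Proposition 5.1.* Put $\bar\kappa=\operatorname{tr}\mathsf C\int(\kappa_{T'}-\kappa_T)$. By Lemma 5.5, the range $t\ge\tau$ in (2.3) contributes
$$\frac{\bar\kappa}{4\pi}\int_\tau^\infty e^{-t}\frac{dt}t+O_\prec(\Lambda^{-1})=-\bar\kappa\Big(\ell_\tau+\frac1{2\pi}\Big)+O_\prec(\Lambda^{-1}).$$
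For $t\le\tau$, Duhamel's formula and the last claim of Lemma 5.6 give
$$\operatorname{tr}e^{-tH}=\operatorname{tr}e^{-t\Delta_A}-\frac1{4\pi}\int\operatorname{tr}M+O_\prec(t\varepsilon^{-1}\Lambda^4),$$
and likewise for $H'$. Both meshes have the same total area. So by Lemma 5.6 this range contributes
$$\frac{\operatorname{tr}\mathsf C}2\Big(\sum_\sigma|\sigma|\langle\ell^2\rangle_\sigma-\sum_f|f|\langle\ell^2\rangle_f\Big)+\bar\kappa\,\ell_\tau+O_\prec(\Lambda^{-1}).$$
The terms with $\ell_\tau$ cancel, and (4.2) gives
$$\log\det H'-\log\det H=2(v_{T'}-v_T)+O_\prec(\Lambda^{-1}).$$
Thus the prefactors in (5.2) agree up to a factor $1+O(\varepsilon^c)$. So do the expectations, by Proposition 5.4 and Corollaries 2.2 and 2.5. ∎

## 6 The continuum limit

We first take the limit on closed surfaces and then pass to bordisms by doubling.

**Theorem 6.1.** *For closed $\Sigma$ there is an almost everywhere positive $z_\Sigma\in L^1(\mathrm{YM})$ with the following property. For every $\theta$, every sufficiently small $\varepsilon$ and every $(\varepsilon,\theta)$-mesh $T$,*
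$$\|z_T-z_\Sigma\|_{L^1(\mathrm{YM})}\le\varepsilon^c.$$

*Proof.* We may assume that $\Sigma$ is connected. By Lemma 4.1, Proposition 5.1 extends to any two $(\varepsilon,\theta)$-meshes, with a union of four bad events. Proposition 4.5 bounds the integrands on these events. So
$$\|z_T-z_{T'}\|_1\le\varepsilon^c(1+\|z_T\|_1).\tag{6.1}$$
Take meshes $T_j$ at the scales $2^{-j}$. Consecutive ones are both $(2^{-j},\theta')$-meshes for a fixed $\theta'$. By (6.1) the norms $\|z_{T_j}\|_1$ are bounded, and then the sequence is Cauchy at a geometric rate. Any other mesh is compared with a suitable $T_j$ by (6.1).

By the Borel–Cantelli lemma, almost every $U$ lies in only finitely many bad events. For such $U$ the numbers $\log z_{T_j}(U)$ converge to a finite limit. So $z_\Sigma(U)>0$. ∎

**Theorem 6.2.** *For every bordism $\Sigma$ and every $\theta$, the operators $\mathcal Z_T(\Sigma)$ converge in Hilbert–Schmidt norm as $\varepsilon\to0$. The limit $\mathcal Z(\Sigma)$ is independent of the meshes. Together with $Y\mapsto\mathcal H_Y$, these limits define a Hermitian symmetric monoidal functor.*

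*Proof.* Let $\hat\Sigma$ be the double of $\Sigma$, with the doubled Wilson lines. For two $(\varepsilon,\theta)$-meshes $T,T'$ on $\Sigma$, put $T$ on one half of $\hat\Sigma$ and $T'$ on the other. This is an $(\varepsilon,\theta)$-mesh of $\hat\Sigma$. By Proposition 4.5 and Theorem 6.1,
$$\langle\mathcal Z_T(\Sigma),\mathcal Z_{T'}(\Sigma)\rangle_{HS}=\mathcal Z_{T\cup T'}(\hat\Sigma)=\int\mathcal W\,z_{\hat\Sigma}\,d\mathrm{YM}+O(\varepsilon^c).\tag{6.2}$$
The main term does not depend on the meshes. Applying (6.2) to $(T,T)$, $(T,T')$ and $(T',T')$ gives
$$\|\mathcal Z_T(\Sigma)-\mathcal Z_{T'}(\Sigma)\|_{HS}^2=O(\varepsilon^c).$$
Summing over dyadic scales proves convergence and independence of the meshes. In particular, the limit is invariant under isometries.

The identities of Proposition 4.5 pass to the limit. Cylinders of length zero need no mesh: we send them to the unitaries induced by the corresponding isometries. ∎

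The fusion rule of [RS] survives the coupling to matter.

**Corollary 6.3.** *Suppose that two closed Wilson lines, labelled $R$ and $R'$, have parallel orientations and bound an annulus. Keep the first fixed and let the area of the annulus tend to zero. Then $\mathcal Z(\Sigma)$ converges to the amplitude with a single line labelled $R\otimes R'$.*

*Proof.* Cut the annulus along an arc and apply Lemma 4.2 to the resulting face. The Wilson factors then converge boundedly in measure. As in (6.2), the squared distance of the amplitudes is an integral against $z_{\hat\Sigma}\,d\mathrm{YM}$, and it tends to zero by dominated convergence. ∎

## 7 The Hamiltonian

It remains to show that no states are lost in the limit. It suffices to treat a circle $Y$, possibly with marked points. Put $Z_t=\mathcal Z(Y\times[0,t])$.

**Theorem 7.1.**

1. *If $Y$ has no marked points, the largest eigenvalue of $Z_t$ is simple. Its eigenfunction $\Psi_0$ is positive almost everywhere.*
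2. *For every $Y$, the $Z_t$ form a strongly continuous semigroup of self-adjoint trace-class operators, with $Z_t\to\mathrm{id}$ strongly as $t\to0$.*

### 7.1 Preparations

By Theorem 6.2, $Z_t=Z_{t/2}^*Z_{t/2}$ is non-negative and of trace class, and the $Z_t$ have a common eigenbasis. Our constants are uniform on the tori $Y\times\mathbb R/t\mathbb Z$ with $1\le t\le2$. So $\operatorname{tr}Z_t$ is bounded on this interval.

Each eigenvalue is a multiplicative function of $t$ which is bounded on an interval. It is therefore zero or an exponential. Hence $Z_t=Z_1^{\,t}$, and as $t\to0$ it converges strongly to the projection $\Pi$ onto $(\ker Z_1)^\perp$. Part 2 says that $\Pi=\mathrm{id}$.

We work on the torus $Y\times\mathbb R/\mathbb Z$. Let $T_j$ be the nested meshes obtained from the $2^j\times2^j$ grids by adding parallel diagonals. Let $\pi_j^U$ be the normalised interacting Higgs measure from (5.2), and put
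$$\pi_j=z_{T_j}(U)\,\mathrm{YM}(dU)\,\pi_j^U.$$
Write $c_t=(u_t,\varphi_t)$ for the fields on the grid circle $Y_t=Y\times\{t\}$.

To compare $T_j$ with $T_{j+1}$, we need a bundle identification which is trivial along two given grid circles. That of Lemma 4.3 has this property. In Proposition 5.4, replace $\lambda$ by $(1-\chi)\lambda$, where $\chi$ is a cutoff to the $\varepsilon$-neighbourhood of the circles.

The inequality $|d|\phi||\le|D\phi|$ gives $\|\phi\|_{L^4}\le C\|H^{1/2}\phi\|$. Therefore
$$\|H^{1/2}(e^{\chi\lambda}-1)\phi\|\prec\varepsilon\|H^{1/2}\phi\|+\|1_{\operatorname{supp}\chi}\,\phi\|\prec\varepsilon^{1/4}\|H^{1/2}\phi\|.$$
So we still have $A'-A\prec1$ and $\pm(H'-H)\le\delta H$ with $\delta\prec\Lambda^{-1}$. Corollary 2.5 then gives the following statement, off the bad event.

> $(*)$ Let $O_j$ and $O_{j+1}$ be tuples, of fixed length, of polynomials of degree at most $n$ in the coupled fields. Suppose $\|O_j-O_{j+1}\|_2\le2^{-cj}$. Then their laws under $\pi_j^U$ and $\pi_{j+1}^U$ are within $2^{-c'j}$ in the bounded Lipschitz distance.

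### 7.2 Proof of Part 1

Let $\Psi\ge0$ be the kernel of $Z_{1/2}$, and let $\mathcal S=\{\Psi=0\}$. We show that $\mathcal S$ is a null set. The claim then follows from the Perron–Frobenius theorem.

The law of $(c_0,c_{1/2})$ under $\pi_j$ converges in total variation to $\Psi^2\,\nu_Y\otimes\nu_Y$. Let $h$ be a smooth $V$-valued function on $Y_0\cup Y_{1/2}$ which vanishes near the base points. Parallel transport from the base points turns it into a section of $E$.

Fix $U$ outside all but finitely many bad events. For one large $j$, extend $h$ to a smooth section $h_j$ on the torus. Carry it to all finer meshes by the identifications of Section 7.1. These preserve its pointwise norm and its restriction to the circles.

Let $S_\pm$ be the increments of the Higgs action under $\phi\mapsto\phi\pm h_j$. The Cameron–Martin formula gives
$$\int\Phi(\phi\pm h_j)\,e^{-S_\pm}\,d\pi_j^U=\int\Phi\,d\pi_j^U\tag{7.1}$$
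for bounded $\Phi$. Moreover,
$$S_++S_-=\langle h_j,(\Delta_A-\kappa_{T_j}\mathsf C)h_j\rangle+I_{Q_h}(\phi),\qquad Q_h=P(\phi+h_j)+P(\phi-h_j)-2P(\phi).$$
Call the first term $E_j$. The form bound gives $E_{j+1}-E_j\prec\Lambda^{-1}(|E_j|+\|h_j\|^2)$, so $E_j$ is bounded. By Lemma 2.4 and $(*)$, the laws of the second term converge.

By (7.1) with $\Phi=1$, we have $\pi_j^U(S_-<-b)\le e^{-b}$. Hence $\pi_j^U(S_+>b)\to0$ as $b\to\infty$, uniformly in $j$. Using (7.1) again,
$$\pi_j^U(\mathcal S-h)\le e^b\,\pi_j^U(\mathcal S)+\pi_j^U(S_+>b).$$

Now $\pi_j(\mathcal S)\to0$. By Theorem 6.1, $\pi_j^U(\mathcal S)\to0$ for almost all $U$, along a subsequence. The last inequality and the $L^1$-convergence of $z_{T_j}$ then give $\int_{\mathcal S-h}\Psi^2=0$. The same holds for $-h$. So $\mathcal S$ is invariant under translation by $h$, up to null sets.

A countable family of such $h$ is dense in the Cameron–Martin space $H^{1/2}$ of each $\mu_u$. By ergodicity of Gaussian measures under these translations [Bo], almost every section $\mathcal S_u$ has measure $0$ or $1$.

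The holonomy marginal of $\Psi^2\,\nu_Y\otimes\nu_Y$ is a marginal of $z_\Sigma\,\mathrm{YM}$. It is equivalent to Haar measure, since $z_\Sigma>0$. So almost every $\mathcal S_u$ has measure $0$. ∎

### 7.3 Proof of Part 2

Consider averages $y=\int h(s)\varphi(s)\,ds\in V$. Here $h$ is a smooth real function supported inside an edge of $Y$, and $\varphi$ is transported to the initial vertex of that edge.

Let $\Phi$ be a bounded Lipschitz equivariant function of $u$ and finitely many such averages, with values in $R_Y$. Since $\Psi_0>0$, the functions $\Phi\Psi_0$ are dense in $\mathcal H_Y$.

Let $t=2^{-i}$, and let $w_t$ be the transport from $Y_0$ to $Y_t$ along the vertical lines through the marked points. For $j\ge i$ put
$$\mathcal E_j(t)=\int|\Phi(c_t)-w_t\Phi(c_0)|^2\,d\pi_j.$$

*Claim:* $\mathcal E_j(t)\le Ct^c$ for all $j\ge i$.

First let $j=i$, so that $\varepsilon=t$. Consider the rectangles between $Y_0$ and $Y_t$ whose vertical sides are grid lines or pass through vertices of $Y$. By Lemma 4.2 and (4.1), we may assume that their holonomies are $1+O_\prec(t^{1/2})$. Inside one grid rectangle, the holonomy of $A$ around a sub-rectangle is $1+O_\prec(t)$.

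Choose the gauge in which vertical transport at the vertices of $Y$ is trivial. Then $u_t-u_0\prec t^{1/2}$. The difference $y_t-y_0$ is the sum of two terms. One is an integral of the vertical covariant derivative of $\phi$ over the strip. The other is an integral of $\varphi_0$ against a function of size $O_\prec(t^{1/2})$.

Under $\mathbb P_H$ both terms have variance $O_\prec(t)$, the first because $H\ge D^*D$ and the second by (2.1). The second statement of Corollary 2.5 now gives $\mathcal E_i(t)\le Ct^c$.

Next compare $j$ with $j+1$. A component of $y_0$ or $y_t$ has the form $\langle\phi,\jmath\rangle$, where $\jmath$ is a bounded density on a circle. By (2.1), $\|(H+s)^{-1/2}\jmath\|\le C(1+s)^{-1/4}$. Use $H^{-1/2}=\frac1\pi\int_0^\infty s^{-1/2}(H+s)^{-1}ds$ and the resolvent identity to get
$$\|(H^{-1/2}-H'^{-1/2})\jmath\|\le C\delta\int_0^\infty s^{-1/2}(1+s)^{-3/4}ds\prec\Lambda^{-1}.$$
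By $(*)$ and Theorem 6.1, $|\mathcal E_{j+1}(t)-\mathcal E_j(t)|\le C2^{-cj}$. Summing over $j$ proves the claim.

Let $Z_t^\circ$ be the cylinder operator of the unmarked circle. Regard $\Phi$ as a multiplication operator from its state space to $\mathcal H_Y$. By Theorem 6.2,
$$\lim_{j\to\infty}\mathcal E_j(t)=2\operatorname{tr}(\Phi^*\Phi\,Z_1^\circ)-2\operatorname{tr}(\Phi^*Z_t\Phi\,Z^\circ_{1-t}).$$
Letting $t\to0$ and using the claim, we find
$$\operatorname{tr}\big(\Phi^*(1-\Pi)\Phi\,Z_1^\circ\big)=0.$$
Hence $(1-\Pi)\Phi\Psi_0=0$. These vectors $\Phi\Psi_0$ are dense, so $\Pi=\mathrm{id}$. ∎
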